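\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\En}{\mathcal{E}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\rank}{rank}

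\begin{document}

\title{Topological bounds for the curvature of Einstein four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete Ricci-flat $4$-manifold of finite topological type has square integrable curvature, with no assumption on its volume growth or holonomy. In fact the normalized $L^2$ energy and the second Betti number differ by at most a universal constant. This follows from a local $L^2$ curvature estimate for Einstein $4$-manifolds, in which the noncollapsing assumption of Cheeger and Naber is replaced by a bound on the rank of the intersection form. As an application, a complete Ricci-flat $4$-manifold is flat if $\pi_1$ is infinite and $\pi_2$ has finite rank.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

On a closed Einstein $4$-manifold the Chern--Gauss--Bonnet formula reads
\begin{equation}\label{eq:closedGB}
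\int_M|\Rm|^2=32\pi^2\chi(M)\, ,
\end{equation}
so that the topology determines the \emph{energy}, i.e., the squared $L^2$ norm of the curvature. This identity underlies the compactness theory for Einstein metrics in dimension $4$. For complete noncompact Ricci-flat $4$-manifolds, the available structure theory takes finite energy, or a stronger decay condition on the curvature, as a hypothesis. This applies to the work of S.~Bando, A.~Kasue and H.~Nakajima on manifolds with Euclidean volume growth \cite{BKN}, to the classification of gravitational instantons by G.~Chen and X.~Chen \cite{ChenChen} and by S.~Sun and R.~Zhang \cite{SunZhang}, and to the study of asymptotically flat ends by X.~Chen and Y.~Li \cite{ChenLi}. Some hypothesis is needed: in 1989 M.~Anderson, P.~Kronheimer and C.~LeBrun constructed complete Ricci-flat $4$-manifolds with infinite energy, see \cite{AKL}. Their examples have infinite second Betti number.

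\subsection{Main results}
In 2006 J.~Cheeger and G.~Tian proved an $\eps$-regularity theorem for Einstein $4$-manifolds that requires no lower volume bound, see \cite{CheegerTian} and Theorem \ref{thm:CT} below. It implies that the curvature of a complete Ricci-flat $4$-manifold with finite energy decays quadratically. Their work leads to the following folklore question, which asks for a noncompact counterpart of \eqref{eq:closedGB}.

\begin{question}\label{q:main}
Does every complete Ricci-flat $4$-manifold of finite topological type have finite energy?
\end{question}

We answer Question \ref{q:main} affirmatively, in a quantitative form:

\begin{theorem}\label{thm:global}
There is a universal constant $C>0$ such that every complete Ricci-flat $4$-manifold $(M,g)$ satisfies
\begin{equation}\label{eq:global}
b_2(M)-C\le \frac{1}{32\pi^2}\int_M|\Rm|^2\le b_2(M)+C\, ,
\end{equation}
where the value $+\infty$ is allowed. In particular, the energy is finite if and only if $b_2(M)<\infty$. In this case, for every $p\in M$ we have $|\Rm|\le C\,\dist(p,\cdot)^{-2}$ outside of a compact set.
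\end{theorem}

\begin{remark}
The multi-Taub--NUT metric with $k$ centers has $b_2=k-1$ and energy $32\pi^2k$. Hence the factor $32\pi^2$ is optimal, and the additive constant cannot be dropped.
\end{remark}

\begin{remark}
Under the assumption of Euclidean volume growth, the finiteness of the energy was proved by Cheeger and A.~Naber in \cite{CheegerNaber}. Thus the content of Theorem \ref{thm:global} lies in the collapsed case, where the examples of \cite{AKL} occur. We do not claim that $b_2(M)<\infty$ forces $M$ to have finite topological type.
\end{remark}

The result of Cheeger and Naber comes from a local estimate, which had been conjectured by Anderson and was later extended to all dimensions by W.~Jiang and Naber in \cite{JiangNaber}:

\begin{theorem}[\cite{CheegerNaber}]\label{thm:CN}
If $(M^4,g)$ is complete, $|\Ric|\le 3$ and $\vol(B_1(p))\ge v>0$, then $\int_{B_1(p)}|\Rm|^2\le C(v)$.
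\end{theorem}

The volume assumption cannot be removed, as shown by rescaled multi-Taub--NUT metrics with many centers. Our second result says that, for Einstein metrics, it can be traded for a topological one. Given a $4$-manifold $V$ without boundary, we denote by $\beta(V)\le b_2(V)$ the rank of its intersection form. See Definition \ref{def:beta}, which also covers the nonorientable case.

\begin{theorem}\label{thm:local}
There is a universal constant $C>0$ with the following property. Let $(M^4,g)$ satisfy $\Ric=\lambda g$ with $|\lambda|\le 3$, and assume that $B_{10}(p)$ has compact closure. Then, setting $\beta:=\beta(B_2(p))$,
\begin{equation}\label{eq:local}
\int_{B_1(p)}|\Rm|^2\le 32\pi^2\beta+C(1+\beta)^{3/4}\, .
\end{equation}
\end{theorem}

\begin{remark}
Neither completeness nor a volume bound is assumed. Moreover, $\beta$ is monotone under open embeddings. Therefore Theorem \ref{thm:local} is an a priori estimate for all Einstein metrics on all open subsets of a given $4$-manifold with finite $b_2$. For open subsets of $\R^4$, or of an exotic $\R^4$, the right-hand side of \eqref{eq:local} is a universal constant.
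\end{remark}

A.~Cucinotta, M.~Magnabosco and D.~Semola recently proved that if a complete $(M^n,g)$ has $\Ric\ge0$ and $\pi_1(M)$ contains $\Z^{n-2}$, then the universal cover splits off $\R^{n-2}$, see \cite[Theorem 1.2]{CMS}. In particular, a complete Ricci-flat $4$-manifold whose fundamental group contains $\Z^2$ is flat. Theorem \ref{thm:global} gives a rigidity statement that applies to every infinite fundamental group:

\begin{theorem}\label{thm:rigidity}
There is a universal constant $C>0$ such that every complete, nonflat, Ricci-flat $4$-manifold satisfies
\[
\#\pi_1(M)\le C\big(1+\dim_{\Q}(\pi_2(M)\otimes\Q)\big)\, .
\]
In particular, every complete Ricci-flat metric on $S^1\times\R^3$ is flat.
\end{theorem}

\begin{remark}
The analogous statement under $\Ric\ge 0$ is false, since P.~Nabonnand constructed a complete metric with $\Ric>0$ on $S^1\times\R^3$ in \cite{Nabonnand}. The dependence on $\pi_2$ is also necessary. Indeed, the Riemannian versions of the periodic Schwarzschild metrics of R.~Myers \cite{Myers} and of D.~Korotkin and H.~Nicolai \cite{KorotkinNicolai} have nonflat Ricci-flat quotients with fundamental group $\Z$.
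\end{remark}

\subsection{Discussion of the main ideas}
The natural approach to Theorem \ref{thm:local} is to apply the Chern--Gauss--Bonnet formula to a domain $U$ lying between $B_1(p)$ and $B_2(p)$. There are two errors to control. The first is the boundary integral. The second is topological: $\chi(U)$ may be much larger than $\beta$, since homology classes carried by $\partial U$ are invisible to the intersection form. In the collapsed case the second error is not controlled by the area of $\partial U$, as a hypersurface of tiny area and bounded curvature can have very large Betti numbers.

To handle it we borrow the strategy used in \cite[Section 4.2]{CMS} to prove that the simplicial volume vanishes on manifolds with $\Ric\ge0$ and non-Euclidean volume growth. There, a conformal change of the metric turns a variable scale into the unit scale. The coarea inequality then selects separating spheres that are small in the new metric. Finally, the topology is controlled by a unit-scale result that is insensitive to collapse, namely the Margulis lemma.

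In \cite{CMS} the variable scale is the distance from a point. We use instead the \emph{energy scale} $s(x)$, the largest radius at which the ball centered at $x$ has small energy. By the theorem of Cheeger and Tian, $g$ has bounded curvature at this scale. We measure a sphere by the number $m$ of balls of radius comparable to $s$ needed to cover it. This is, in essence, its covering number in the conformal metric $s^{-2}g$. The proof rests on two observations:
\begin{itemize}
\item[i)] in an annulus of unit size and energy $\En$, some sphere has $m\le C(1+\En^{3/4})$;
\item[ii)] such a sphere can be replaced by a smooth hypersurface whose Gauss--Bonnet boundary term \emph{and} Betti numbers are at most $Cm$, however collapsed the metric is.
\end{itemize}
Hence the energy of a ball is at most $32\pi^2\beta$, plus a sublinear function of the energy of a larger ball. An iteration absorbs the error.

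\begin{remark}
The construction of the hypersurface follows the chopping method of Cheeger and M.~Gromov \cite{CheegerGromov}, with the perturbations organized by colors as in S.~Donaldson's \cite{Donaldson}. Chopping at a variable scale, combined with the Chern--Gauss--Bonnet formula and an iteration, is already central in \cite{CheegerTian}, where it is applied to regions whose Euler characteristic vanishes. The new point here is the sublinear bound on the topology of the cut. The passage from pointwise estimates for harmonic forms to Betti numbers is P.~Li's argument from \cite{Li}.
\end{remark}

\section{Preliminaries}\label{sec:prelim}

Ambient manifolds are smooth, connected and without boundary, but need not be orientable. Domains and hypersurfaces may be disconnected. Homology has real coefficients. The letters $C,c$ denote positive universal constants, which may change from line to line. We use the norm $|\Rm|^2=R_{ijkl}R^{ijkl}$ and write
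\[
\En(A):=\int_A|\Rm|^2\, .
\]
In dimension $4$ this quantity is invariant under rescaling of the metric.

\subsection{Einstein four-manifolds}
The following is \cite[Theorem 0.8]{CheegerTian}.

\begin{theorem}\label{thm:CT}
There exist $\eps_0,C_0>0$ with the following property. Let $(M^4,g)$ satisfy $\Ric=\lambda g$ with $|\lambda|\le3$. If $0<r\le1$, the ball $B_r(x)$ has compact closure and $\En(B_r(x))\le\eps_0$, then $|\Rm|\le C_0r^{-2}$ on $B_{r/2}(x)$.
\end{theorem}

By scaling, the restriction $r\le1$ is not needed when $\lambda=0$. An Einstein metric evolves by homotheties under the Ricci flow. Hence W.-X.~Shi's local derivative estimates \cite{Shi}, which do not involve the injectivity radius, show that under the assumptions of Theorem \ref{thm:CT}
\begin{equation}\label{eq:shi}
|\nabla^k\Rm|\le A_kr^{-2-k}\quad\text{on }B_{r/4}(x)\, ,\quad\text{for every }k\ge0\, ,
\end{equation}
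with universal constants $A_k$.

The Gauss--Bonnet integrand of a $4$-manifold is $(32\pi^2)^{-1}(|\Rm|^2-4|\Ric|^2+\mathrm{Scal}^2)$, and the last two terms cancel for Einstein metrics. Therefore Chern's formula for manifolds with boundary \cite{Chern} gives, for every smooth compact domain $U$ in an Einstein $4$-manifold,
\begin{equation}\label{eq:GB}
\big|\En(U)-32\pi^2\chi(U)\big|\le C\int_{\partial U}\big(|\Rm|\,|\mathrm{II}|+|\mathrm{II}|^3\big)\, ,
\end{equation}
where $\mathrm{II}$ is the second fundamental form of $\partial U$.

\subsection{The rank of the intersection form}

\begin{definition}\label{def:beta}
For a possibly disconnected $4$-manifold $V$ without boundary, $\beta(V)$ is the rank of the natural map $H_2(V)\to H_2^{\mathrm{lf}}(V)$ to locally finite (Borel--Moore) homology.
\end{definition}

Clearly $\beta(V)\le b_2(V)$. If $V$ is oriented, $\beta(V)$ is the rank of the intersection form, by Poincar\'e duality. If $V\subset V'$ is open, the map in Definition \ref{def:beta} factors as $H_2(V)\to H_2(V')\to H_2^{\mathrm{lf}}(V')\to H_2^{\mathrm{lf}}(V)$. Hence
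\begin{equation}\label{eq:monotone}
\beta(V)\le\beta(V')\, .
\end{equation}

\begin{lemma}\label{lem:topology}
Let $U\subset M^4$ be a smooth compact domain with interior $V$ and boundary $N$. Set $b(N):=\sum_kb_k(N)$. Then:
\begin{enumerate}
\item $\chi(U)\le\beta(V)+b(N)+2$;
\item if $M$ has a complete metric with $\Ric\ge0$, then $\chi(U)\ge b_2(U)-b(N)-8$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $j_k:H_k(U)\to H_k(U,N)\cong H_k^{\mathrm{lf}}(V)$ be the natural map. The exact sequence of the pair gives
\begin{equation}\label{eq:pair}
b_k(U)\le b_k(N)+\rank j_k\, .
\end{equation}
A component of $U$ with empty boundary must be all of $M$. Hence $b_0(U)\le b_0(N)+1$ and $b_4(U)\le1$. Since $\chi(U)\le b_0(U)+b_2(U)+b_4(U)$ and $\rank j_2=\beta(V)$, item (1) follows from \eqref{eq:pair}.

For item (2), by \eqref{eq:pair} it is enough to show that $j_1$ and $j_3$ have rank at most $4$. Assume first that $M$ is orientable. By Lefschetz duality $j_3$ is the transpose of $j_1$, and $j_1$ factors through $H_1(M)$. By J.~Milnor's theorem \cite{Milnor}, finitely generated subgroups of $\pi_1(M)$ have polynomial growth of degree at most $4$. None of them can surject onto $\Z^5$, and so $b_1(M)\le4$. If $M$ is not orientable, we apply this argument to the preimage of $U$ in the orientation cover. The transfer maps are injective and commute with the $j_k$, so the bounds descend to $U$.
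\end{proof}

\subsection{Three analytic tools}
None of the next three lemmas involves a lower bound on the volume or on the injectivity radius. The first two are standard, and we prove them in Appendix \ref{app}.

\begin{lemma}\label{lem:bump}
For every sequence $(A_k)$ of positive numbers there is a sequence $(K_k)$ such that the following holds. Assume that $B_{10r}(x)\subset M^4$ has compact closure, and that on this ball $|\sec|\le10^{-4}r^{-2}$ and $|\nabla^k\Rm|\le A_kr^{-2-k}$ for every $k$. Then there is a smooth $\varphi:M\to[0,1]$, equal to $1$ on $B_r(x)$ and compactly supported in $B_{2r}(x)$, with $|\nabla^k\varphi|\le K_kr^{-k}$ for every $k$.
\end{lemma}

\begin{lemma}\label{lem:sard}
For every sequence $(K_k)$ and every $\sigma>0$ there is $\eta>0$ such that the following holds. If $u$ is a smooth function on the unit ball of $\R^4$ with $\|u\|_{C^k}\le K_k$ for every $k$, then there is $w\in(-\sigma,\sigma)$ such that
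\[
|u+w-\tfrac12|+|\nabla u|\ge\eta\quad\text{on }\overline{B}_{2/3}(0)\, .
\]
\end{lemma}

\begin{lemma}\label{lem:meanvalue}
Let $N$ be a closed Riemannian $3$-manifold, and let $u\ge0$ be smooth. Assume that $\Ric_N\ge-\Lambda r^{-2}$ and $\Delta u\ge-\Lambda r^{-2}u$ on $B^N_{5r}(x)$. Then
\[
u(x)\le\frac{C(\Lambda)}{\vol_N(B^N_r(x))}\int_{B^N_r(x)}u\, .
\]
\end{lemma}

Lemma \ref{lem:meanvalue} follows from the mean value inequality of Li and R.~Schoen \cite{LiSchoen}, applied on $N\times\R$ to the subharmonic function $(y,t)\mapsto e^{\sqrt{\Lambda}\,t/r}u(y)$.

\section{Slicing at the energy scale}\label{sec:slicing}

This section is devoted to the following statement, from which all our results will be deduced.

\begin{proposition}\label{prop:slice}
Let $(M^4,g)$ satisfy $\Ric=\lambda g$ with $|\lambda|\le3$, and assume that $B_{10}(p)$ has compact closure. Given $1\le a<b\le2$, set
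\[
\delta:=b-a\, ,\qquad A:=B_b(p)\setminus B_a(p)\, .
\]
Then there is a smooth compact domain $U$, possibly with empty boundary, such that $B_a(p)\subset U\subset B_b(p)$ and
\begin{equation}\label{eq:slice}
b(\partial U)+\big|\En(U)-32\pi^2\chi(U)\big|\le C\big(\delta^{-4}+\delta^{-1}\En(A)^{3/4}\big)\, .
\end{equation}
\end{proposition}

In Section \ref{sec:sphere} we select a sphere that is covered by few balls at the energy scale. In Section \ref{sec:level} we replace it by a level set with uniform estimates. The geometry and the topology of this level set are studied in Section \ref{sec:geometry}, and the proof is concluded in Section \ref{sec:proofslice}. The notation of Proposition \ref{prop:slice} is in force throughout. Every ball to which we apply the Bishop--Gromov inequality is contained in $B_{10}(p)$.

\subsection{Selection of a sphere}\label{sec:sphere}
Consider the compact set
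\[
K:=\{x:\ a+\delta/4\le\dist(p,x)\le b-\delta/4\}\, .
\]
For $x\in K$ we define the energy scale
\[
s(x):=\max\{r\in(0,\delta/10]:\ \En(B_r(x))\le\eps_0\}\, .
\]
The function $s$ is positive. It is also $1$-Lipschitz, since $B_{s(x)-\dist(x,y)}(y)\subset B_{s(x)}(x)$. Moreover $B_{2s(x)}(x)\subset A$, and
\begin{equation}\label{eq:heavy}
\En(B_{2s(x)}(x))>\eps_0\quad\text{whenever }s(x)<\delta/10\, .
\end{equation}
By \eqref{eq:shi} we can fix a universal $\tau\in(0,10^{-3})$ such that, setting $r(x):=\tau s(x)$,
\begin{equation}\label{eq:bounded}
|\sec|\le10^{-6}r(x)^{-2}\, ,\qquad|\nabla^k\Rm|\le A_kr(x)^{-2-k}\qquad\text{on }B_{100r(x)}(x)\, ,
\end{equation}
for every $x\in K$ and every $k\ge0$.

Choose a maximal family of points $x_i\in K$ such that the balls $B_{r_i/4}(x_i)$ are pairwise disjoint, where $r_i:=r(x_i)$. The family is finite, because $r$ has a positive lower bound on $K$. We abbreviate $B_{tr_i}(x_i)$ by $tB_i$, and $B_{r_i}(x_i)$ by $B_i$.

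\begin{lemma}\label{lem:cover}
The following hold:
\begin{enumerate}
\item if $100B_i\cap100B_j\neq\emptyset$, then $r_i/2\le r_j\le2r_i$, and for each $i$ this happens for at most $C$ indices $j$;
\item the balls $B_i$ cover $K$;
\item $\sum_ir_i\le C\big(\delta^{-3}+\En(A)^{3/4}\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Proof of (1) and (2):} If $x,y\in K$ and $B_{100r(x)}(x)$ meets $B_{100r(y)}(y)$, then
\[
|r(x)-r(y)|\le\tau\,\dist(x,y)\le100\tau\,(r(x)+r(y))\, .
\]
Hence the two radii agree up to a factor $2$. For fixed $i$, the balls $\frac14B_j$ with $100B_j\cap100B_i\neq\emptyset$ are thus disjoint, have radius at least $r_i/8$, and lie in $301B_i$. By the Bishop--Gromov inequality there are at most $C$ of them.

If $x\in K$, by maximality $B_{r(x)/4}(x)$ meets some $\frac14B_i$. Then $r(x)\le2r_i$ and $\dist(x,x_i)<3r_i/4$.

\medskip
\textbf{Proof of (3):} For an integer $\ell\ge0$, let $J_\ell$ be the set of indices with $2^{-\ell-1}<r_i\le2^{-\ell}$. The balls $B_{2^{-\ell-3}}(x_i)$, $i\in J_\ell$, are disjoint and contained in $B_3(p)$. By the Bishop--Gromov inequality, each of them has volume at least
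\[
c\,2^{-4\ell}\vol(B_5(x_i))\ge c\,2^{-4\ell}\vol(B_3(p))\, .
\]
Therefore
\begin{equation}\label{eq:count1}
\#J_\ell\le C2^{4\ell}\, .
\end{equation}
In particular, there are at most $C\delta^{-4}$ indices with $s(x_i)=\delta/10$, and their contribution to $\sum_ir_i$ is at most $C\delta^{-3}$.

Let $J'_\ell\subset J_\ell$ consist of the indices with $s(x_i)<\delta/10$. The balls $B_{2s(x_i)}(x_i)$, $i\in J'_\ell$, have radius at most $2^{1-\ell}/\tau$, and their centers are $2^{-\ell-3}$-separated. By the Bishop--Gromov inequality again, each point belongs to at most $C$ of them. They are contained in $A$, so \eqref{eq:heavy} yields
\begin{equation}\label{eq:count2}
\#J'_\ell\le C\,\En(A)\, .
\end{equation}
By \eqref{eq:count1} and \eqref{eq:count2},
\[
\sum_{\ell\ge0}\sum_{i\in J'_\ell}r_i\le C\sum_{\ell\ge0}2^{-\ell}\min\{2^{4\ell},\En(A)\}\le C\,\En(A)^{3/4}\, .
\]
For the last inequality, we split the sum according to whether $2^{4\ell}\le\En(A)$ or not, and add up two geometric series.
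\end{proof}

For $t\in[a+\delta/4,b-\delta/4]$ let $I(t):=\{i:\ |\dist(p,x_i)-t|<r_i\}$. Then $\int\#I(t)\,dt\le2\sum_ir_i$. By Lemma \ref{lem:cover} (3) we can therefore fix $t$ in this interval such that $I:=I(t)$ has cardinality
\begin{equation}\label{eq:m}
m:=\#I\le C\big(\delta^{-4}+\delta^{-1}\En(A)^{3/4}\big)\, .
\end{equation}
By Lemma \ref{lem:cover} (2), the sphere $S:=\{\dist(p,\cdot)=t\}$ is covered by the balls $B_i$ with $i\in I$.

\subsection{A uniformly regular level set}\label{sec:level}

\begin{lemma}\label{lem:level}
There is a smooth function $f:M\to\R$ such that:
\begin{enumerate}
\item $f>1/2$ on $S$, and $\{f\ge1/2\}$ is a compact subset of $\bigcup_{i\in I}2B_i$;
\item $r_i|\nabla f|+r_i^2|\nabla^2f|\le C$ on $10B_i$, for every $i\in I$;
\item $r_i|\nabla f|\ge c$ on $\{f=1/2\}\cap10B_i$, for every $i\in I$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $i\in I$ we apply Lemma \ref{lem:bump} at $x_i$ with radii $r_i$ and $3r_i$, which is possible by \eqref{eq:bounded}. We obtain functions $\varphi_i$ and $\psi_i$ with values in $[0,1]$. The first equals $1$ on $B_i$ and is supported in $2B_i$. The second equals $1$ on $3B_i$ and is supported in $6B_i$. We look for $f$ of the form
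\begin{equation}\label{eq:ansatz}
f=\sum_{i\in I}\varphi_i+\sum_{i\in I}w_i\psi_i\, ,\qquad|w_i|\le1\, .
\end{equation}
By Lemma \ref{lem:cover} (1), every such function satisfies
\begin{equation}\label{eq:derivatives}
r_i^k|\nabla^kf|\le C_k\quad\text{on }10B_i\, ,\quad\text{for every }i\in I\text{ and }k\ge0\, ,
\end{equation}
with universal constants $C_k$. This gives item (2).

Again by Lemma \ref{lem:cover} (1), we can partition $I$ into a universal number $Q$ of classes $I_1,\dots,I_Q$, so that within each class the balls $6B_i$ are pairwise disjoint. There is then a universal $L\ge1$ such that, for every $q$ and every $i\in I$,
\begin{equation}\label{eq:L}
\Big|\sum_{j\in I_q}w_j\psi_j\Big|+r_i\Big|\nabla\sum_{j\in I_q}w_j\psi_j\Big|\le L\max_{j\in I_q}|w_j|\quad\text{on }2B_i\, .
\end{equation}

We choose the coefficients one class at a time. Set $f_0:=\sum_{i\in I}\varphi_i$ and $\sigma_1:=1/8$. Assume that we have defined a function $f_{q-1}$ of the form \eqref{eq:ansatz} and a universal number $\sigma_q>0$. For $i\in I_q$ consider
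\[
u_i(v):=f_{q-1}\big(\exp_{x_i}(3r_iv)\big)\, ,\qquad v\in T_{x_i}M\, ,\ |v|<1\, .
\]
By \eqref{eq:bounded}, the map $v\mapsto\exp_{x_i}(3r_iv)$ is a local diffeomorphism on the unit ball. It pulls $r_i^{-2}g$ back to a metric that is uniformly equivalent to the Euclidean one and has universal $C^k$ bounds, see \cite{Eichhorn}. Hence, by \eqref{eq:derivatives}, the $u_i$ satisfy universal $C^k$ bounds for every $k$. Let $w_i\in(-\sigma_q,\sigma_q)$ be given by Lemma \ref{lem:sard}, and set
\[
f_q:=f_{q-1}+\sum_{i\in I_q}w_i\psi_i\, .
\]
For $i\in I_q$ we have $f_q=f_{q-1}+w_i$ on $3B_i$. Moreover, every point of $2B_i$ has the form $\exp_{x_i}(3r_iv)$ with $|v|<2/3$. So there is a universal $\eta_q>0$ such that
\begin{equation}\label{eq:transverse}
|f_q-\tfrac12|+r_i|\nabla f_q|\ge\eta_q\quad\text{on }2B_i\, ,\quad\text{for every }i\in I_q\, .
\end{equation}
We continue with $\sigma_{q+1}:=\min\{\sigma_q/2,\eta_q/(4L)\}$, and finally set $f:=f_Q$.

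Since $\sum_q\sigma_q\le1/4$, we have $|f-f_0|\le1/4$. Also, $f_0\ge1$ on $S$ and $f_0$ is compactly supported in $\bigcup_{i\in I}2B_i$. This proves item (1).

By \eqref{eq:L}, on each ball $2B_i$ we have
\[
|f-f_q|+r_i|\nabla(f-f_q)|\le L\sum_{q'>q}\sigma_{q'}\le2L\sigma_{q+1}\le\eta_q/2\, .
\]
Together with \eqref{eq:transverse}, this shows that $r_i|\nabla f|\ge\frac12\min_q\eta_q$ on $\{f=1/2\}\cap2B_i$, for every $i\in I$. By item (1), a point of $\{f=1/2\}\cap10B_i$ lies in $2B_j$ for some $j\in I$, and then $r_j\le2r_i$. Item (3) follows.
\end{proof}

We define
\begin{equation}\label{eq:U}
U:=\{\dist(p,\cdot)\le t\}\cup\{f\ge1/2\}\, .
\end{equation}
This is a compact set with $B_a(p)\subset U\subset B_b(p)$. Since $f>1/2$ on $S$, the set $\{\dist(p,\cdot)\le t\}$ lies in the interior of $U$. Since $1/2$ is a regular value of $f$, it follows that $U$ is a smooth domain with boundary
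\[
N:=\partial U=\{f=1/2\}\cap\{\dist(p,\cdot)>t\}\, .
\]
The level set $\{f=1/2\}$ does not meet $S$, so $N$ is a union of its connected components. Finally, $N$ is covered by the $m$ balls $2B_i$, $i\in I$.

\subsection{Geometry and topology of the slice}\label{sec:geometry}
We denote by $\area$ the Riemannian measure of $N$, and by $B^N_r(x)$ its intrinsic balls. The next lemma says that $N$ is collapsed exactly as much as the ambient space.

\begin{lemma}\label{lem:area}
For every $i\in I$ the following hold:
\begin{enumerate}
\item $|\mathrm{II}|\le Cr_i^{-1}$ and $|\Rm_N|\le Cr_i^{-2}$ on $N\cap10B_i$;
\item $\area(N\cap2B_i)\le Cr_i^{-1}\vol(B_i)$;
\item $\area(B^N_{r_i}(x))\ge c\,r_i^{-1}\vol(B_i)$ for every $x\in N\cap2B_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
We rescale so that $r_i=1$. Item (1) follows from $|\mathrm{II}|\le|\nabla^2f|/|\nabla f|$, Lemma \ref{lem:level}, \eqref{eq:bounded} and the Gauss equation.

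By items (2) and (3) of Lemma \ref{lem:level}, there is a universal $c_0\in(0,1)$ such that $c\le|\nabla f|\le C$ on the $c_0$-neighborhood $W\subset5B_i$ of $N\cap4B_i$. On $W$ the vector field $X:=\nabla f/|\nabla f|^2$ satisfies $c\le|X|\le C$ and $|\nabla X|\le C$. Let $\Phi_z$ be its flow. There is a universal $z_0>0$ such that, for $|z|\le z_0$, the map $\Phi_z$ is defined on the $(c_0/2)$-neighborhood of $N\cap4B_i$, takes it into $W$, and has a differential that distorts lengths by a factor at most $2$. Note that $f\circ\Phi_z=f+z$. Therefore
\[
F:(N\cap4B_i)\times(-z_0,z_0)\to5B_i\, ,\qquad F(y,z):=\Phi_z(y)\, ,
\]
is injective. Since $X$ is orthogonal to the level sets of $f$, the Jacobian of $F$ lies between $c$ and $C$. Hence
\[
\area(N\cap4B_i)\le C\vol(5B_i)\le C\vol(B_i)\, ,
\]
which proves item (2).

Let now $x\in N\cap2B_i$. If $c_1\le c_0/2$ is a sufficiently small universal constant, then $|f-1/2|<z_0$ on $B_{c_1}(x)$. On this ball we can define
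\[
P(y):=\Phi_{1/2-f(y)}(y)\in\{f=1/2\}\, .
\]
We have $P(x)=x$ and $|dP|\le C$. After decreasing $c_1$, the map $P$ sends each minimizing geodesic from $x$ in $B_{c_1}(x)$ to a curve in $\{f=1/2\}$ which starts at $x$ and has length less than $1$. Such a curve stays in $N$, because $N$ is a union of components of the level set. Thus $P(B_{c_1}(x))\subset B^N_1(x)\subset N\cap3B_i$. Since $y=F(P(y),f(y)-1/2)$, we obtain
\[
B_{c_1}(x)\subset F\big(B^N_1(x)\times(-z_0,z_0)\big)\, .
\]
By the upper bound on the Jacobian and the Bishop--Gromov inequality,
\[
\area(B^N_1(x))\ge c\vol(B_{c_1}(x))\ge c\vol(B_3(x))\ge c\vol(B_i)\, .\qedhere
\]
\end{proof}

The volumes of the balls $B_i$ may be arbitrarily small. However, they cancel in the following estimate.

\begin{lemma}\label{lem:betti}
We have $b(N)\le Cm$.
\end{lemma}

\begin{proof}
Fix $k\in\{0,1,2,3\}$. Let $\alpha_1,\dots,\alpha_{b_k(N)}$ be an $L^2$-orthonormal basis of the harmonic $k$-forms on the closed manifold $N$. The function $\Theta:=\sum_l|\alpha_l|^2$ does not depend on the basis, and $\int_N\Theta=b_k(N)$.

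Let $i\in I$ and $x\in N\cap2B_i$, so that $B^N_{5r_i}(x)\subset N\cap10B_i$. By Lemma \ref{lem:area} (1) and the Weitzenb\"ock formula, every harmonic $k$-form $\alpha$ satisfies $\Delta|\alpha|^2\ge-Cr_i^{-2}|\alpha|^2$ on this intrinsic ball. If $\|\alpha\|_{L^2(N)}=1$, Lemma \ref{lem:meanvalue} and Lemma \ref{lem:area} (3) give
\[
|\alpha|^2(x)\le\frac{C}{\area(B^N_{r_i}(x))}\le\frac{Cr_i}{\vol(B_i)}\, .
\]
Since $\dim\Lambda^kT^*_xN\le3$, we can choose the orthonormal basis so that at most three of its elements are nonzero at $x$. Hence $\Theta\le Cr_i/\vol(B_i)$ on $N\cap2B_i$. By Lemma \ref{lem:area} (2),
\[
b_k(N)\le\sum_{i\in I}\int_{N\cap2B_i}\Theta\le C\sum_{i\in I}\frac{r_i}{\vol(B_i)}\cdot\frac{\vol(B_i)}{r_i}=Cm\, .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:slice}}\label{sec:proofslice}
Let $U$ be as in \eqref{eq:U}. We combine \eqref{eq:GB} with \eqref{eq:bounded}, Lemma \ref{lem:area} and Bishop's inequality $\vol(B_i)\le Cr_i^4$, to get
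\[
\big|\En(U)-32\pi^2\chi(U)\big|\le C\sum_{i\in I}r_i^{-3}\area(N\cap2B_i)\le C\sum_{i\in I}\frac{\vol(B_i)}{r_i^4}\le Cm\, .
\]
Together with Lemma \ref{lem:betti} and \eqref{eq:m}, this proves \eqref{eq:slice}.\qed

\section{The energy estimates}\label{sec:estimates}

We first prove the local estimate. The global one will follow by rescaling, together with a second application of Proposition \ref{prop:slice}.

\subsection{Proof of Theorem \ref{thm:local}}
We may assume that $\beta<\infty$. Set $E(r):=\En(B_r(p))$, and note that $E(2)<\infty$ because $B_2(p)$ has compact closure.

Given $1\le a<b\le2$, let $U$ be the domain provided by Proposition \ref{prop:slice}. Its interior is contained in $B_2(p)$. By Lemma \ref{lem:topology} (1) and \eqref{eq:monotone}, we have $\chi(U)\le\beta+b(\partial U)+2$. Since $E(a)\le\En(U)$ and $b-a\le1$, \eqref{eq:slice} gives
\begin{equation}\label{eq:recursive}
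E(a)\le32\pi^2\beta+\frac{C}{(b-a)^4}+\frac{C}{b-a}\,E(b)^{3/4}\, .
\end{equation}
By Young's inequality with exponents $4$ and $4/3$,
\begin{equation}\label{eq:young}
E(a)\le\frac12E(b)+32\pi^2\beta+\frac{C}{(b-a)^4}\, .
\end{equation}
Let $\theta:=(3/4)^{1/4}$ and $a_k:=2-\theta^k/2$. Then $a_0=3/2$ and $(a_{k+1}-a_k)^{-4}\le C(4/3)^k$. Iterating \eqref{eq:young} we find, for every $k\ge1$,
\[
E(3/2)\le2^{-k}E(2)+\sum_{l=0}^{k-1}2^{-l}\Big(32\pi^2\beta+C(4/3)^l\Big)\, .
\]
Letting $k\to\infty$ we obtain $E(3/2)\le C(1+\beta)$. We insert this bound in \eqref{eq:recursive}, with $a=1$ and $b=3/2$, and get \eqref{eq:local}.\qed

\subsection{Proof of Theorem \ref{thm:global}}
Fix $p\in M$. We will prove the stronger chain of inequalities
\begin{equation}\label{eq:chain}
b_2(M)-C\le\frac{\En(M)}{32\pi^2}\le\beta(M)+C\, .
\end{equation}

\textbf{Step 1:} We claim that $\En(M)<\infty$ if $\beta(M)<\infty$.

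For every $R>0$ the metric $R^{-2}g$ is complete and Ricci-flat. By Theorem \ref{thm:local}, \eqref{eq:monotone} and the scale invariance of the energy,
\[
\En(B_R(p))\le32\pi^2\beta(M)+C(1+\beta(M))^{3/4}\, .
\]
The claim follows by letting $R\to\infty$. In particular, if $\En(M)=\infty$ then $\beta(M)=b_2(M)=\infty$, and \eqref{eq:chain} holds. From now on we assume that $\En(M)<\infty$.

\medskip
\textbf{Step 2:} We prove \eqref{eq:chain}.

For all sufficiently large $R$ we have $\En(M\setminus B_R(p))\le1$. We apply Proposition \ref{prop:slice} to $R^{-2}g$ with $a=1$ and $b=2$. This gives smooth compact domains $U_R\supset B_R(p)$ with
\[
b(\partial U_R)+\big|\En(U_R)-32\pi^2\chi(U_R)\big|\le C\, .
\]
By both items of Lemma \ref{lem:topology} and by \eqref{eq:monotone},
\[
b_2(U_R)-C\le\frac{\En(U_R)}{32\pi^2}\le\beta(M)+C\, .
\]
As $R\to\infty$ we have $\En(U_R)\to\En(M)$. Moreover $b_2(M)\le\liminf_{R\to\infty}b_2(U_R)$, since any finite family of cycles is contained in $U_R$ for $R$ large. This proves \eqref{eq:chain}, and hence \eqref{eq:global}.

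\medskip
\textbf{Step 3:} We prove the curvature decay.

If $d:=\dist(p,x)$ is large enough, then $\En(B_{d/2}(x))\le\En(M\setminus B_{d/2}(p))\le\eps_0$. Theorem \ref{thm:CT} then gives $|\Rm|(x)\le4C_0d^{-2}$.\qed

\section{Further applications}\label{sec:applications}

We begin with the rigidity theorem stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:rigidity}]
If $\En(M)\le\eps_0$, then Theorem \ref{thm:CT}, applied to arbitrarily large balls, shows that $M$ is flat. Hence $\En(M)>\eps_0$. Let $\widetilde M$ be the Riemannian universal cover. By Theorem \ref{thm:global},
\[
\eps_0\cdot\#\pi_1(M)\le\#\pi_1(M)\cdot\En(M)=\En(\widetilde M)\le32\pi^2\big(b_2(\widetilde M)+C\big)\, .
\]
By Hurewicz's theorem, $b_2(\widetilde M)=\dim_\Q(\pi_2(M)\otimes\Q)$. This proves the inequality. The last assertion follows because $S^1\times\R^3$ has infinite $\pi_1$ and trivial $\pi_2$.
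\end{proof}

There is a similar restriction on symmetries that need not act freely or discretely.

\begin{corollary}
A complete, nonflat, Ricci-flat $4$-manifold with $b_2<\infty$ has compact isometry group.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:global}, $|\Rm|$ tends to zero at infinity. So the set where $|\Rm|$ attains its positive maximum is nonempty and compact. This set is invariant under all isometries, and the isometry group acts properly.
\end{proof}

Finally, Theorem \ref{thm:local} limits the number of places where curvature can concentrate. For closed manifolds, a bound in terms of $\chi(M)$ follows from \eqref{eq:closedGB} and Theorem \ref{thm:CT}, as in \cite{CheegerTian}. The following bound is local.

\begin{corollary}
Under the assumptions of Theorem \ref{thm:local}, for every $0<r\le1/2$ there is a family of at most $C(1+\beta)$ balls of radius $2r$ such that $|\Rm|\le C_0r^{-2}$ at all points of $B_{1/2}(p)$ outside of their union.
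\end{corollary}

\begin{proof}
Let $Z$ be the set of points $x\in B_{1/2}(p)$ with $\En(B_r(x))>\eps_0$. By Theorem \ref{thm:CT}, $|\Rm|\le C_0r^{-2}$ on $B_{1/2}(p)\setminus Z$. The balls of radius $r$ centered at the points of a $2r$-separated subset of $Z$ are disjoint and lie in $B_1(p)$. By Theorem \ref{thm:local}, such a subset has at most $C(1+\beta)$ elements. If it is maximal, the concentric balls of radius $2r$ cover $Z$.
\end{proof}

\appendix

\section{Cut-off functions and transversality}\label{app}

The first proof uses the Riemannian convolution of R.~Greene and H.~Wu \cite{GreeneWu}. Working on tangent spaces makes the estimates independent of the injectivity radius, as in \cite{CheegerGromov}.

\begin{proof}[Proof of Lemma \ref{lem:bump}]
We rescale so that $r=1$. Let $\zeta:M\to[0,1]$ be continuous, equal to $1$ on $B_{5/4}(x)$ and to $0$ outside $B_{7/4}(x)$. Let $\rho$ be a fixed smooth radial probability density on $\R^4$, supported in $B_{1/8}(0)$. For $y\in B_3(x)$ set
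\[
\varphi(y):=\int_{T_yM}\zeta(\exp_yv)\,\rho(v)\,dv\, ,
\]
and extend $\varphi$ by zero. Then $0\le\varphi\le1$, $\varphi=1$ on $B_1(x)$, and $\varphi=0$ outside $B_{15/8}(x)$.

It remains to prove smoothness and to bound the derivatives at a point $y\in B_2(x)$. By the bound on the sectional curvature, $\exp_y$ is a local diffeomorphism on the ball of radius $2$ in $T_yM$. On this ball, $\hat g:=\exp_y^*g$ is uniformly equivalent to the Euclidean metric, and its $C^k$ norms are bounded in terms of $(A_k)$, see \cite{Eichhorn}. Let $\widehat{\exp}$ be the exponential map of $\hat g$. Since $\exp_y$ is a local isometry from $\hat g$ to $g$, for $z$ near $0$ we have
\[
\varphi(\exp_yz)=\int_{T_z(T_yM)}\zeta\big(\exp_y(\widehat{\exp}_zv)\big)\,\rho(v)\,dv\, ,
\]
where $|v|$ and $dv$ are computed with respect to $\hat g_z$.

The map $\widehat{\exp}_0$ is the identity. Hence, for $z$ near $0$, $\widehat{\exp}_z$ is a diffeomorphism from $\{|v|<1/4\}$ onto its image. Changing variables,
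\[
\varphi(\exp_yz)=\int_{|z'|<1}\kappa(z,z')\,\zeta(\exp_yz')\,dz'\, ,
\]
where the kernel $\kappa$ is smooth and depends only on $\rho$ and $\hat g$. By the smooth dependence of geodesics on their initial data and by the inverse function theorem, the $z$-derivatives of $\kappa$ at $z=0$ are bounded in terms of $(A_k)$. Since $0\le\zeta\le1$, the function $\varphi$ is smooth near $y$ and $|\nabla^k\varphi|(y)\le K_k$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sard}]
Suppose that the statement fails. Then there are functions $u_j$ satisfying the given bounds and such that
\[
\min_{\overline{B}_{2/3}(0)}\big(|u_j+w-\tfrac12|+|\nabla u_j|\big)<\frac1j\quad\text{for every }w\in(-\sigma,\sigma)\, .
\]
By the Arzel\`a--Ascoli theorem, a subsequence converges smoothly on compact sets to a smooth function $u$. Passing to the limit, we see that $1/2-w$ is a critical value of $u$ for every $w\in(-\sigma,\sigma)$. This contradicts Sard's theorem.
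\end{proof}

\end{document}
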